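\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Prob}{P|\mathrm{prec}|\sum_j w_jC_j}
\newcommand{\calT}{\mathcal T}
\newcommand{\calS}{\mathcal S}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{A 2.596-Approximation for Scheduling Precedence-Constrained Jobs\\ to Minimize Total Weighted Completion Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time $2.596$-approximation for non-preemptive scheduling of precedence-constrained jobs on identical machines, under the total weighted completion time objective. Job sizes are arbitrary and the number of machines is part of the input. This improves the ratio $2+2\ln 2+\epsilon\approx 3.387$ of [Li, FOCS 2017], and the new ratio also bounds the integrality gap of Li's time-indexed LP relaxation.

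The main ingredient is a combinatorial algorithm that reserves machines for jobs of high priority. Applied to a Sidney decomposition, it does well on the instances where our LP rounding does badly.
\end{abstract}

\section{Introduction}

Minimizing total weighted completion time under precedence constraints is a basic problem in scheduling. On one machine it has a $2$-approximation \cite{HSSW97}, which is optimal under a variant of the Unique Games Conjecture \cite{BK09}. Much less is known for several machines and non-preemptive jobs. The difficulty is to decide when a machine should be left idle: a long job started now may block an important job that becomes available a moment later. In this paper we give two ways to control this effect, and show that their weaknesses are complementary.

\subsection{Definition of the Problem and Our Results}

An instance of $\Prob$ consists of $m$ identical machines, a set $J$ of $n$ jobs with sizes $p_j\in\mathbb Z_{>0}$ and weights $w_j\in\mathbb Z_{\ge0}$, and a partial order $\prec$ on $J$. Job $j$ needs one machine for an uninterrupted interval of length $p_j$, and a machine runs one job at a time. If $k\prec j$, then $k$ must complete before $j$ starts. The goal is to minimize $\sum_j w_jC_j$, where $C_j$ is the completion time of $j$.

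Hall, Schulz, Shmoys and Wein \cite{HSSW97} obtained the ratio $7$, and Munier, Queyranne and Schulz \cite{MQS98,QS06} obtained $4$. Li \cite{Li17} used a time-indexed LP to reach $2+2\ln2+\epsilon$. To our knowledge this is the best published ratio; see also \cite{JW23}. We prove the following.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time $2.596$-approximation algorithm for $\Prob$. Moreover, the time-indexed LP relaxation of \cite{Li17} for this problem has integrality gap at most $2.596$.
\end{theorem}

The proof relies on a second result, which involves no LP and no weights. Let $q_j$ be the largest total size of a precedence chain ending at $j$, including $j$. For $A\subseteq J$, write $p(A)=\sum_{j\in A}p_j$ and $w(A)=\sum_{j\in A}w_j$. An \emph{ordered partition} is a partition of $J$ into \emph{blocks} $J_1,\dots,J_K$ such that no job has a predecessor in a later block. Let $J_{<i}=J_1\cup\dots\cup J_{i-1}$.

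\begin{theorem}\label{thm:blocks}
Given an ordered partition, one can find in polynomial time a valid schedule in which
\[
C_j\ \le\ 2q_j+\frac{2p(J_{<i})+p(J_i)}{m-1/2}\qquad\text{for every $i$ and every } j\in J_i .
\]
\end{theorem}

We do not determine the optimal ratio for $\Prob$, and we do not reach the ratio $1+\sqrt2$ that Li \cite{Li17} proved for unit sizes. Our analysis would give $1+\sqrt2+O(1/m)$ if the term $2q_j$ could be replaced by $q_j$. However, the coefficient of $q_j$ in Theorem~\ref{thm:blocks} cannot be lowered at all (Claim~\ref{claim:tight}).

\subsection{Our Techniques}

\paragraph{Backward List Scheduling}
For $\theta\in(0,1]$, consider the time at which the LP has completed a $\theta$ fraction of each job. These are the usual $\alpha$-points \cite{PSW98,HSSW97,Goe97}, which Li uses for unit sizes. They form a schedule that respects $\prec$ but may use too many machines. We repair it by a form of job-driven list scheduling \cite{MQS98}, run with time reversed. A long job then delays another job only by the part of it that lay before the completion of that job. This is also the part that the LP pays for.

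\paragraph{Reserving Machines}
In the schedule just described, a large mass of unimportant jobs can still hold up an important chain. Theorem~\ref{thm:blocks} prevents this. The closest earlier result is the Delay List algorithm of Chekuri, Motwani, Natarajan and Stein \cite{CMNS01}, from which we take the idea of charging deliberate idle time to work of higher priority. Given a list and $\beta>0$, it guarantees $C_j\le(1+1/\beta)q_j+(1+\beta)P_j/m$, where $P_j$ is the total size of the list up to $j$. For $\beta=1$, all of this work is counted twice. We count the block of $j$ only once. To do so, we let a block start as a whole while some machines stay reserved for earlier blocks. The size of the reservation is found by simulation, and the failure of a smaller reservation exhibits enough work to pay for the idle time.

\paragraph{Combining the Two Schedules}
We apply Theorem~\ref{thm:blocks} to a Sidney decomposition \cite{Sid75}. The weighted sum of the terms $2p(J_{<i})+p(J_i)$ is then exactly twice the single-machine lower bound of \cite{CM99,MQW03}. So if this schedule is expensive, either the chains or that lower bound must be large. Long chains force the LP to pay for small values of $\theta$. A large single-machine bound forces it to pay for large values of $\theta$. A differential inequality connects the two ranges.

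\subsection{Other Related Work}

Graham's list scheduling \cite{Gra69} is a $2$-approximation for the makespan objective, and Svensson \cite{Sve10} proved a matching conditional lower bound. For weighted completion time, the ratio $2+\epsilon$ is known for unit sizes on a constant number of machines \cite{GKL19}, and for one machine with release dates \cite{SY17}. With preemption, $3$-approximations are given in \cite{HSSW97,JW23}.

\paragraph{Organization}
Section~\ref{sec:main} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:blocks}, which is proved in Section~\ref{sec:blocks}. As described there, the algorithms take time polynomial in $T=p(J)$. Section~\ref{sec:poly} removes this dependence. We assume $m\le n$, since otherwise every job can complete at time $q_j$. We specify only the interval of each job, because intervals that cover no point more than $m$ times can be assigned to $m$ machines greedily.

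\section{Scheduling to Minimize Total Weighted Completion Time}\label{sec:main}

\subsection{Time-Indexed LP Relaxation and the Algorithm}

Each job $j$ has a finite set $\calT_j$ of allowed completion times, all integers at least $p_j$. Until Section~\ref{sec:poly}, take $\calT_j=\{p_j,\dots,T\}$. The variable $x_{j,t}\ge0$, for $t\in\calT_j$, indicates that $j$ completes at time $t$. We minimize $\sum_jw_j\sum_t t\,x_{j,t}$ subject to
\begin{align}
\sum_t x_{j,t}&=1 &&\forall j,\label{lp:assign}\\
\sum_{j,t}x_{j,t}\,\big|(t-p_j,t]\cap(0,\tau]\big|&\le m\tau &&\forall \tau\in\textstyle\bigcup_j\calT_j,\label{lp:volume}\\
\sum_{t\le\tau}x_{j,t}&\le\sum_{t\le\tau-p_j}x_{k,t} &&\forall k\prec j,\ \tau\in\calT_j.\label{lp:prec}
\end{align}
Here $|\cdot|$ denotes length. The LP of \cite{Li17} bounds the load of each unit time slot by $m$, and summing those constraints gives \eqref{lp:volume}. So every solution to that LP is a solution to ours. Fix any feasible solution $x$, and let $\LP$ be its value.

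A vector $c$ is a \emph{free schedule} if $c_j\ge p_j$ for all $j$, and $c_j\ge c_k+p_j$ whenever $k\prec j$. It lists the completion times of a schedule on unlimited machines, and it satisfies $c_j\ge q_j$. Define
\[
V_c(\tau)=\frac1m\sum_k\big|(c_k-p_k,c_k]\cap(0,\tau]\big| .
\]
For $\theta\in(0,1]$, let $c^\theta_j$ be the least $\tau$ with $\sum_{t\le\tau}x_{j,t}\ge\theta$. By \eqref{lp:prec}, $c^\theta$ is a free schedule. It is non-decreasing in $\theta$, and the number of distinct vectors $c^\theta$ is at most the number of variables.

A \emph{Sidney decomposition} is an ordered partition in which each $J_i$ maximizes $w(D)/p(D)$ over the non-empty sets $D\subseteq J\setminus J_{<i}$ such that $J_{<i}\cup D$ is closed under predecessors. One can be computed in polynomial time \cite{CM99,MQW03}.

Our algorithm runs Algorithm~\ref{alg:backward} on every distinct $c^\theta$. It also applies Theorem~\ref{thm:blocks} to a Sidney decomposition. It returns the cheapest of these schedules, whose cost we denote by $\ALG$.

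\begin{algorithm}[ht]
\caption{backward-list-scheduling$(c)$, for a free schedule $c$}\label{alg:backward}
\begin{algorithmic}[1]
\STATE number the jobs so that $c_1\ge c_2\ge\dots\ge c_n$, and let $D_0=0$
\FOR{$j=1,\dots,n$}
\STATE let $D_j\ge D_{j-1}$ be the least number such that the point $\rho_j=c_1-c_j+D_j$ lies in fewer than $m$ of the intervals $[\rho_k,\rho_k+p_k)$, $k<j$
\ENDFOR
\STATE schedule each job $j$ to complete at time $c_j+D_n-D_j$\label{step:mirror}
\STATE cut out all periods in which no job runs, and return the schedule\label{step:cut}
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

\paragraph{Bounding the Cost of Backward List Scheduling}

\begin{lemma}\label{lemma:backward}
Algorithm~\ref{alg:backward} returns a valid schedule with $C_j\le(1-1/m)c_j+V_c(c_j)$ for all $j$.
\end{lemma}

\begin{proof}
The points $\rho_j$ are non-decreasing, so by the choice of $D_j$ the intervals $[\rho_j,\rho_j+p_j)$ cover no point more than $m$ times. Step~\ref{step:mirror} reflects these intervals by the map $y\mapsto c_1+D_n-y$. Relative to $c$, it delays job $j$ by $D_n-D_j\ge0$. A predecessor of $j$ has a larger number than $j$, so it is delayed no more than $j$. Thus the schedule is valid, and Step~\ref{step:cut} keeps it valid.

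Fix $j$ and let $D=D_n-D_j$. The period before the completion of $j$ is the reflection of $[\rho_j,c_1+D_n)$. For each $k>j$, every point of $[c_1-c_k+D_{k-1},\rho_k)$ is covered $m$ times. This interval has length $D_k-D_{k-1}$ and lies in $[\rho_{k-1},\rho_k)$. So we have found $D$ units of time before the completion of $j$ in which all machines are busy.

Next we bound the work to the right of $\rho_j$. A job $k>j$ contributes at most $p_k$. A job $k\le j$ contributes $\max\{0,\rho_k+p_k-\rho_j\}\le\max\{0,c_j-c_k+p_k\}$, since $D_k\le D_j$. In both cases the bound equals $|(c_k-p_k,c_k]\cap(0,c_j]|$. So the work is at most $mV_c(c_j)$.

After Step~\ref{step:cut} we have $C_j=D+N$, where $N\le c_j$ and some machine is busy throughout the other $N$ units of time. Hence $mD+N\le mV_c(c_j)$, and $C_j\le V_c(c_j)+(1-1/m)N$.
\end{proof}

For $\theta,\theta'\in(0,1]$, define
\begin{align*}
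W(\theta)&=\sum_jw_jc_j^\theta, & I(\theta)&=\int_0^\theta W(y)\dd y,\\
S(\theta,\theta')&=\sum_jw_jV_{c^{\theta'}}(c_j^\theta), & F(\theta)&=\int_0^\theta S(y,y)\dd y .
\end{align*}
The functions $W$ and $S$ are piecewise constant, and $S$ is non-decreasing in its first argument. For uniformly random $\theta$ we have $\Pr[c^\theta_j=t]=x_{j,t}$. Hence $I(1)=\LP$, and Constraint~\eqref{lp:volume} at the times $\tau=c^\theta_j$ gives
\begin{equation}\label{eq:capacity}
W(\theta)\ge\int_0^1S(\theta,\theta')\dd\theta' .
\end{equation}
By Lemma~\ref{lemma:backward}, $\ALG\le(1-1/m)W(y)+S(y,y)$ for every $y$. Integrating, we get
\begin{equation}\label{eq:first}
F(\theta)\ge\theta\cdot\ALG-(1-1/m)I(\theta).
\end{equation}

\paragraph{Bounding the Cost of the Sidney Schedule}
For the Sidney decomposition $J_1,\dots,J_K$, let
\[
Q=\sum_jw_jq_j,\qquad Z=\frac1m\sum_iw(J_i)\big(2p(J_{<i})+p(J_i)\big).
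\]
Theorem~\ref{thm:blocks} gives $\ALG\le2Q+\frac{m}{m-1/2}Z$, and therefore
\begin{equation}\label{eq:second}
2Q+Z\ge\Big(1-\frac1{2m}\Big)\ALG .
\end{equation}
The next lemma extends the lower bound of \cite{CM99,MQW03} from one schedule to a pair of schedules.

\begin{lemma}\label{lemma:sidney}
For all $\theta,\theta'\in(0,1]$, we have $S(\theta,\theta')+S(\theta',\theta)\ge Z$.
\end{lemma}

\begin{proof}
For $j\in J_i$, let $r_j=w(J_i)/p(J_i)$. These ratios do not increase from one block to the next, as otherwise $J_i\cup J_{i+1}$ would have a larger ratio than $J_i$. Let $U\subseteq J$ be closed under successors. The set $J_i\setminus U$ is empty or was a candidate for $J_i$, so $w(J_i\setminus U)\le\sum_{j\in J_i\setminus U}r_jp_j$. It follows that $w(U)\ge\sum_{j\in U}r_jp_j$. Applying this to level sets, we get $\sum_jw_j\phi_j\ge\sum_jr_jp_j\phi_j$ for every non-negative vector $\phi$ that is non-decreasing along $\prec$.

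Take $\phi_j=p(\{k:c^{\theta'}_k\le c^\theta_j\})$, which is at most $mV_{c^{\theta'}}(c^\theta_j)$. Then
\[
mS(\theta,\theta')\ge\sum_{j,k}\min\{r_j,r_k\}\,p_jp_k\,\mathbf 1\big[c^{\theta'}_k\le c^\theta_j\big].
\]
Exchanging $\theta$ with $\theta'$ and $j$ with $k$ gives the same bound for $mS(\theta',\theta)$, with the indicator $\mathbf 1[c^\theta_j\le c^{\theta'}_k]$. The two indicators sum to at least $1$, and $\sum_{j,k}\min\{r_j,r_k\}p_jp_k=mZ$.
\end{proof}

\paragraph{Combining the Two Bounds}

\begin{lemma}\label{lemma:combine}
For all $0<v\le u<1$,
\[
\LP\ \ge\ ue^{v-u}\big(vQ+(1-v)\ALG\big)+\frac{(1-u)^2}{2}Z+\frac{(1-u)(e^{-u}-1+u)}{m}\ALG .
\]
\end{lemma}

\begin{proof}
For $\theta'\le\theta$ we have $S(\theta,\theta')\ge S(\theta',\theta')$. So \eqref{eq:capacity} and \eqref{eq:first} give
\[
W(\theta)\ge F(\theta)\ge\theta\cdot\ALG-I(\theta).
\]
Let $G(\theta)=I(\theta)+(1-\theta)\ALG$. This function is continuous and piecewise linear, and the last inequality says that $G'\ge-G$. Thus $e^\theta G(\theta)$ is non-decreasing. We have $G(0)=\ALG$, and $I(v)\ge vQ$ because $c^\theta_j\ge q_j$. Comparing $u$ with $v$ and with $0$, we obtain
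\begin{equation}\label{eq:ode}
G(u)\ge e^{v-u}\big(vQ+(1-v)\ALG\big),\qquad I(u)\ge(e^{-u}-1+u)\ALG .
\end{equation}

Now integrate \eqref{eq:capacity} over $\theta\in(u,1]$. The region $\theta'\le u$ contributes at least $(1-u)F(u)$. By Lemma~\ref{lemma:sidney}, the region $\theta'>u$ contributes at least $(1-u)^2Z/2$. Using \eqref{eq:first} again,
\[
\LP\ge I(u)+(1-u)F(u)+\frac{(1-u)^2}2Z\ge uG(u)+\frac{1-u}mI(u)+\frac{(1-u)^2}2Z .
\]
The lemma follows from \eqref{eq:ode}.
\end{proof}

Choose $v=0.292$ and $u=0.637$. Then $ue^{v-u}>0.45113$, $(1-u)^2/2>0.06586$, and $(1-u)(e^{-u}-1+u)>0.05$. By Lemma~\ref{lemma:combine} and \eqref{eq:second},
\[
\LP\ \ge\ 0.3194\,\ALG+0.06586\,(2Q+Z)+\frac{0.05}m\ALG\ \ge\ 0.38526\,\ALG .
\]
Therefore
\begin{equation}\label{eq:ratio}
\ALG\le2.5957\cdot\LP .
\end{equation}
This proves the integrality gap in Theorem~\ref{thm:main}, and the approximation ratio when $T$ is polynomial.

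\section{Scheduling an Ordered Partition with Machine Reservations}\label{sec:blocks}

In this section we prove Theorem~\ref{thm:blocks}. Its bound is invariant under scaling, so we multiply all sizes by $4$ and assume $p_j\ge4$. We number the jobs block by block, in an order that extends $\prec$.

\subsection{The Reservation Algorithm}

The algorithm keeps the real time $t$ and a \emph{clock} $X$. Both are integers and start at $0$. Blocks are admitted one at a time. Each admitted job $j$ has an integer \emph{slot} $z_j$, the clock value at which it is to start. An admitted job is \emph{pending} until it starts, and the slot of a pending job is always at least $X$. A job started at time $s_j$ is \emph{running} as long as $t<s_j+p_j$. The schedule is built from three operations:
\begin{itemize}
\item a \emph{start} starts a pending job and takes no time;
\item a \emph{tick} increases both $t$ and $X$ by $1$ (tick $Y$ takes the clock from $Y$ to $Y+1$);
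\item a \emph{stall} increases $t$ by $1$ and leaves $X$ unchanged.
\end{itemize}
Running jobs are processed during both ticks and stalls. An operation is \emph{performed} at the time it begins. Tick $Y$ is \emph{late} if it is performed after time $2Y$. The algorithm will have no late tick, so job $j$ will start by time $2z_j$.

\begin{definition}
Fix a state of the algorithm and a set $A$ of admitted jobs. The \emph{agenda} of $A$ is the following infinite sequence: the starts of the pending jobs of $A$ with slot $X$, in increasing order of their numbers; tick $X$; the starts of those with slot $X+1$; tick $X+1$; and so on. An \emph{execution} of $A$ performs the agenda in order, with stalls inserted.

Let $k\ge1$. An execution is \emph{$k$-eager} if it stalls only when at least $k$ jobs of $A$ are running. It is \emph{$k$-bounded} if it performs an item of the agenda only when fewer than $k$ jobs of $A$ are running. The \emph{$k$-run} of $A$ is the unique execution with both properties. We say $k$ \emph{suffices} for $A$ if the $k$-run has no late tick.
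\end{definition}

Note that a $k$-run stalls whenever $k$ jobs are running, even if the next item is a tick. The following is a version of the standard monotonicity of first-come-first-served queues.

\begin{lemma}\label{lemma:compare}
Let $E$ be a $k$-eager execution and $E'$ a $k$-bounded execution of the same agenda, from the same state. Then $E$ performs every item no later than $E'$ does.
\end{lemma}

\begin{proof}
Suppose $o$ is the first item for which this fails, and $E'$ performs $o$ at time $t$. All earlier items occur in $E$ no later than in $E'$. So at time $t$, the execution $E$ stalls with $o$ as its next item, and has at least $k$ running jobs. In $E'$ these jobs start before $o$, and no earlier than they do in $E$. So they are all running when $E'$ performs $o$, a contradiction.
\end{proof}

In particular, if $k$ suffices then so does $k+1$, since the $(k+1)$-run is $k$-eager.

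Algorithm~\ref{alg:reserve} has one \emph{phase} for each block. In phase $i$ we write $A=J_{<i}$ and $B=J_i$. A phase is divided into \emph{epochs}. At the beginning of an epoch we set the \emph{reservation} $R$ to the least $k\ge1$ that suffices for $A$. If $R=1$, the epoch lasts for the rest of the phase. If $R\ge2$, let tick $H$ be the last late tick of the $(R-1)$-run of $A$. It exists because $t-2X$ falls with every tick once all jobs are complete. The epoch then ends when the algorithm has performed tick $H$, or when the phase ends.

\begin{algorithm}[ht]
\caption{reservation-scheduling$(J_1,\dots,J_K)$}\label{alg:reserve}
\begin{algorithmic}[1]
\FOR{$i=1,\dots,K$}
\STATE admit $B=J_i$ with slots $z_j=X+1+q_j-p_j$, and begin an epoch for $A=J_{<i}$
\WHILE{$m$ does not suffice for $A\cup B$}
\IF{$m$ jobs are running}
\STATE stall
\ELSIF{the next item in the agenda of $A\cup B$ starts a job of $B$, and $m-R$ jobs of $B$ are running}
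\STATE \emph{postpone}: raise the slots of the pending jobs of $B$ by $1$, one job at a time in decreasing order of their numbers, and stop as soon as $m$ suffices for $A\cup B$
\ELSE
\STATE perform the next item in the agenda of $A\cup B$; if this ends the epoch, begin a new one
\ENDIF
\ENDWHILE
\ENDFOR
\STATE complete the schedule by following the $m$-run of $J$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

\paragraph{Validity of the Schedule}

\begin{lemma}\label{lemma:ontime}
In every phase, $R\le m$ and $R$ strictly decreases from one epoch to the next. During an epoch, the operations of the algorithm, restricted to $A$, are $R$-eager. No tick of the algorithm is late.
\end{lemma}

\begin{proof}
When a phase begins, $m$ suffices for $A$: either $A=\emptyset$ and $t=0$, or this is the condition that ended the previous phase. At that moment no job of $B$ is running.

Consider an epoch that begins with at most $m-R$ running jobs of $B$. The algorithm preserves this bound. It stalls only when $m$ jobs are running, and then at least $R$ of them are in $A$. The slots of $A$ do not change during the phase, so the algorithm follows the agenda of $A$ and is $R$-eager. Extend its operations in the epoch by the $R$-run of $A$, and compare the result with the $R$-run from the beginning of the epoch. By Lemma~\ref{lemma:compare}, no tick is late.

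If the epoch ends with tick $H$, extend it by the $(R-1)$-run instead. The result is $(R-1)$-eager. So its ticks after $H$ occur no later than in the $(R-1)$-run from the beginning of the epoch, where they are not late. Thus $R-1$ suffices when the next epoch begins, and the bound on running jobs of $B$ holds for the new reservation. Finally, the concluding $m$-run has no late tick because $m$ suffices for $J$.
\end{proof}

\begin{lemma}\label{lemma:volume}
Suppose that at some moment of a phase, $m$ does not suffice for $A\cup B$. Let $U$ be the work done so far during ticks. Then $p(A)+p(B)\ge mX+U$.
\end{lemma}

\begin{proof}
Continue with the $m$-run of $A\cup B$. Some tick $Y\ge X$ is performed after time $2Y$, so more than $Y$ stalls have occurred by then, counting from time $0$. In each of them, $m$ jobs of $A\cup B$ are running.
\end{proof}

The jobs of $A$ have smaller numbers than those of $B$. So after a full postponement no pending job has slot $X$, and the next operation is a tick unless the phase ends. By Lemma~\ref{lemma:volume}, every phase therefore terminates.

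\begin{lemma}
Algorithm~\ref{alg:reserve} produces a valid schedule.
\end{lemma}

\begin{proof}
A job starts only when fewer than $m$ jobs are running. For the precedence constraints, call $z_j-(q_j-p_j)$ the \emph{offset} of $j$. We claim that offsets are always non-decreasing along $\prec$.

Just before a postponement, all pending jobs of $B$ have the same offset. It is at most $X$, since one of them has slot $X$. Hence no offset ever exceeds $X+1$, which is the offset given to a new block. Within $B$, suppose the claim has held so far, $k\prec j$, and the slot of $k$ is about to be raised. Then $z_j>z_k\ge X$, so $j$ is pending and its slot was raised earlier in the same postponement. This proves the claim.

For $k\prec j$ we have $q_k\le q_j-p_j$, so the final slots satisfy $z_j\ge z_k+p_k$. Thus at least $p_k$ ticks separate the start of $k$ from the start of $j$.
\end{proof}

\paragraph{Bounding the Reserved Machine Time}
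Apart from postponements, the operations in a phase are those of the $m$-run of $A\cup B$. None of them is a late tick, so they do not change whether $m$ suffices. This gives the following property, which is all that we use about the stopping rule from now on.
\begin{itemize}
\item[$(*)$] A phase either performs no operation and no postponement, or it ends when a single slot is raised. In the second case, $m$ does not suffice for $A\cup B$ just before this raise, and suffices just after it.
\end{itemize}

\begin{lemma}\label{lemma:phase}
When a phase begins, we have $mX\le p(A)$, and either $X=0$ or $R=m$.
\end{lemma}

\begin{proof}
Both statements hold in the first phase. Assume they hold for a phase with sets $A$ and $B$, and consider the end of that phase. The inequality $mX\le p(A\cup B)$ follows from $(*)$ and Lemma~\ref{lemma:volume}, or from the assumption if the phase did nothing. It remains to show that $m-1$ does not suffice for $A\cup B$, when $X>0$ and $m\ge2$.

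Suppose the phase did nothing. Deleting the starts of $B$ from the $(m-1)$-run of $A\cup B$ leaves an $(m-1)$-bounded execution of $A$. Since $m-1$ does not suffice for $A$, Lemma~\ref{lemma:compare} shows that it has a late tick.

Otherwise the phase ended by raising the slot of some job $j$. Let $E$ be the $m$-run of $A\cup B$ just before the raise, and let $E'$ be the $(m-1)$-run just after it. Delete the start of $j$ from both. They become executions of the same agenda, that of $(A\cup B)\setminus\{j\}$, with $E$ being $(m-1)$-eager and $E'$ being $(m-1)$-bounded. Since $E$ has a late tick, so does $E'$.
\end{proof}

Fix a phase. Give \emph{charge} $m-1$ to each tick of the earlier phases. Give charge $R-1$ to each tick of this phase, where $R$ is the reservation during that tick. The next lemma is the key step.

\begin{lemma}\label{lemma:charge}
The total charge is at most $p(A)$.
\end{lemma}

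\begin{proof}
Let epoch $e=0,1,\dots$ begin at clock value $X_e$ and have reservation $R_e$. An epoch with $R_e=1$ is the last one and adds no charge. If $R_0=1$, the total charge is $(m-1)X_0$, which is $0$ by Lemma~\ref{lemma:phase}. So we consider only epochs with $R_e\ge2$. For such an epoch, put $X_{e+1}=H+1$, even if the phase ends before tick $H$. Define
\[
\Gamma_0=(m-1)X_0,\qquad\Gamma_{e+1}=\Gamma_e+(R_e-1)(X_{e+1}-X_e),\qquad A_e=\{j\in A:z_j<X_e\}.
\]
Let $\calS_e$ be the schedule of $A$ that follows the algorithm until epoch $e$ begins, and then follows the $(R_e-1)$-run. We prove by induction that in $\calS_e$, the jobs of $A_{e+1}$ receive at least $\Gamma_{e+1}$ units of work before time $2X_{e+1}$. This gives $\Gamma_{e+1}\le p(A)$, and hence the lemma.

In $\calS_e$, tick $X_{e+1}-1$ is late, so it ends at time $2X_{e+1}$ or later. Before that time, therefore, $\calS_e$ processes only jobs of $A_{e+1}$ and performs only ticks numbered below $X_{e+1}$.

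For $e=0$, it follows that $[0,2X_1)$ contains at least $X_1$ stalls. In each of them, including those of earlier phases, at least $R_0-1$ jobs of $A$ are running. The work is thus at least $(R_0-1)X_1$, which equals $\Gamma_1$ by Lemma~\ref{lemma:phase}.

Let $e\ge1$. All jobs of $A_e$ have started when epoch $e$ begins. The algorithm is $(R_{e-1}-1)$-eager during epoch $e-1$, so by Lemma~\ref{lemma:compare} it starts these jobs no later than $\calS_{e-1}$ does. By induction, they receive at least $\Gamma_e$ units of work before time $2X_e$ in $\calS_e$. Epoch $e$ begins before time $2X_e$, because the algorithm has no late tick. So in $\calS_e$, the period $[2X_e,2X_{e+1})$ belongs to the $(R_e-1)$-run and contains at most $X_{e+1}-X_e$ ticks. It therefore contains at least $X_{e+1}-X_e$ stalls, each with at least $R_e-1$ running jobs. This adds $\Gamma_{e+1}-\Gamma_e$ units of work.
\end{proof}

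\paragraph{Bounding the Completion Times}
Suppose a phase begins at clock value $X_0$ and contains $f$ postponements, counting an interrupted one. We claim that
\begin{equation}\label{eq:offset}
(2m-1)(X_0+f-1)\le2p(A)+p(B).
\end{equation}
If $f=0$, this follows from $mX_0\le p(A)$. Otherwise, for each $\ell<f$, the $\ell$-th postponement is followed at once by a tick. Let $R^{(\ell)}$ be the reservation during this tick; then $m-R^{(\ell)}$ jobs of $B$ are running in it. Lemma~\ref{lemma:volume}, applied just before the last raise of the phase, and Lemma~\ref{lemma:charge} give
\begin{align*}
p(A)+p(B)&\ge m(X_0+f-1)+\sum_{\ell<f}\big(m-R^{(\ell)}\big),\\
p(A)&\ge(m-1)X_0+\sum_{\ell<f}\big(R^{(\ell)}-1\big).
\end{align*}
The sum of these two inequalities is \eqref{eq:offset}.

The final slot of a job $j\in B$ is at most $X_0+1+f+q_j-p_j$. The job starts before tick $z_j$, which is not late. By \eqref{eq:offset} and $p_j\ge4$,
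\[
C_j\le2z_j+p_j\le2q_j+2(X_0+f-1)+4-p_j\le2q_j+\frac{2p(A)+p(B)}{m-1/2}.
\]
This is the bound of Theorem~\ref{thm:blocks}.

\paragraph{Remarks}
If $2q_j$ could be replaced by $q_j$, then Lemma~\ref{lemma:combine} with $u=v=\sqrt2-1$ would give the ratio $1+\sqrt2+O(1/m)$. The following example rules out such a strengthening of Theorem~\ref{thm:blocks}.

\begin{claim}\label{claim:tight}
For every constant $\alpha<2$, there is an instance with an ordered partition for which no valid schedule meets the bound of Theorem~\ref{thm:blocks} with $\alpha q_j$ in place of $2q_j$.
\end{claim}

\begin{proof}
Let $s$ be large and $m=s^2$. The block $J_1$ consists of $s^4$ layers. A layer has $s^2$ unit jobs, all preceding one job of size $s$, which precedes the whole next layer. The block $J_2$ consists of $3s^4$ jobs of size $s^3$ with no precedence constraints. In a schedule meeting the bound, $J_1$ completes by time $\alpha s^5+O(s^4)$, and all jobs complete by a time $D$ with $mD=3s^7+2s^6+O(s^5)$.

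On each machine, remove the intervals of $J_2$ from $[0,D]$. This leaves $O(s^4)$ gaps of total length $2s^6+O(s^5)$, of which the unit jobs fill $s^6$. Let $k_\ell$ be the number of gaps containing unit jobs of layer $\ell$. Within a gap, unit jobs of different layers are separated by at least $s$ units of time with no unit job. Hence $s(\sum_\ell k_\ell-O(s^4))\le s^6+O(s^5)$, so $\sum_\ell k_\ell\le s^5+O(s^4)$. Layer $\ell$ takes time at least $s+s^2/k_\ell$. By the Cauchy--Schwarz inequality, $J_1$ takes time at least $s^5+s^{10}/\sum_\ell k_\ell\ge(2-o(1))s^5$, a contradiction.
\end{proof}

\section{Handling Super-Polynomial $T$}\label{sec:poly}

\paragraph{The LP}
We combine a geometric time grid, as in \cite{HSSW97}, with exact chain lengths. Let $\epsilon=10^{-4}$ and $\mathcal G=\{\lfloor(1+\epsilon)^i\rfloor:0\le i\le\lceil\log_{1+\epsilon}T\rceil\}$. For $k\preceq j$, let $d(k,j)$ be the largest total size of a chain from $k$ to $j$, excluding $k$; thus $d(j,j)=0$. Take
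\[
\calT_j=\{g+d(k,j):g\in\mathcal G,\ k\preceq j\}\cap[p_j,\infty).
\]
The LP now has polynomial size, and Section~\ref{sec:main} applies to it unchanged.

Let $C^*$ be the completion times of an optimal schedule. We may assume that they are integers at most $T$. Choose $g_k\in\mathcal G$ with $C^*_k\le g_k\le(1+\epsilon)C^*_k$, and let $c_j=\max_{k\preceq j}(g_k+d(k,j))$. Then $c$ is a free schedule with $c_j\in\calT_j$. Since $C^*_k+d(k,j)\le C^*_j$, we have $C^*_j\le c_j\le(1+\epsilon)C^*_j$. Moving jobs later cannot violate \eqref{lp:volume}, so $c$ defines a feasible LP solution. Hence the LP optimum is at most $1+\epsilon$ times the optimal cost. By \eqref{eq:ratio}, the approximation ratio is at most $2.5957(1+\epsilon)<2.596$. Algorithm~\ref{alg:backward} takes polynomial time, since each $\rho_j$ is either $c_1-c_j+D_{j-1}$ or the right end of an earlier interval.

\paragraph{The Reservation Algorithm}
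Call a start, a completion, or the end of an epoch an \emph{event}. Between consecutive events, a $k$-run only stalls or only ticks, and each tick lowers $t-2X$ by $1$. So in polynomial time we can compute a $k$-run, decide whether $k$ suffices, and find the last late tick.

By Lemma~\ref{lemma:ontime}, a phase has at most $m$ epochs, so Algorithm~\ref{alg:reserve} has $O(n^2)$ events. Between consecutive events, it either only stalls, or performs a series of ticks followed by a series of pairs, each consisting of a postponement and a tick. We cut a series off once $X>p(J)$, since $m$ then suffices by Lemma~\ref{lemma:volume}. The length of each series, and the state at any position in it, can be computed directly.

We jump to the end of each series without testing the loop condition on the way. If $m$ does not suffice there, we continue. If it does, binary search finds two consecutive states such that $m$ suffices in the second but not in the first. These states differ by a single raised slot, and we end the phase at the second one. This implementation may skip an earlier chance to end a phase. It still satisfies $(*)$, so the analysis of Section~\ref{sec:blocks} applies. This completes the proofs of Theorems~\ref{thm:blocks} and~\ref{thm:main}.

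\end{document}
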